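\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
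\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\git}{/\!/}

\numberwithin{equation}{section}

\begin{document}

\title[Schottky for moduli of principal bundles]{A Schottky theorem for
moduli spaces of principal bundles over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a simply connected simple complex group of rank $\geq 3$, and let
$\cY$ be a smooth quotient stack with a projective good quotient $Y$.
If $\cY$ is homeomorphic to the stack of semistable principal $G$--bundles
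over some compact Riemann surface of genus $g \geq 4$, then $Y$ is isomorphic
to the coarse moduli space of semistable principal $G$--bundles over a unique
compact Riemann surface of genus $g$.
\end{abstract}

\maketitle

\section*{Introduction}
Two classical questions concern the polarized Jacobian of a compact Riemann
surface $X$ of genus $g$. The first is whether it determines $X$, and Torelli's
theorem says that it does. The second, the Schottky problem, is to decide which
principally polarized abelian varieties are Jacobians. Topology is of no help
there: all abelian varieties of dimension $g$ are homeomorphic, and for
$g \geq 4$ most of them are not Jacobians.

For nonabelian moduli spaces, the first question is well understood. It was
answered for vector bundles by Mumford--Newstead \cite{MN}, Tyurin \cite{Ty},
Narasimhan--Ramanan \cite{NR} and Kouvidakis--Pantev \cite{KP}, and for principal
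bundles by Biswas--Hoffmann \cite{BH}. Later work treats automorphisms \cite{Fr}
and moduli stacks \cite{ABGM, GGL}.

The second question has a local answer. Narasimhan--Ramanan \cite{NR} showed that
small deformations of the moduli space of vector bundles with fixed determinant,
of coprime rank and degree, come from deformations of the curve. For stable
principal bundles, see Balaji--Pandey \cite{BP} and the work of Teleman discussed
there. Such results do not control limits of these deformations, or varieties in
other deformation families.

This paper gives a global answer: in higher rank, the only condition is
topological. By a \emph{projective quotient stack} we mean a stack $[U/H]$, where
$H$ is a reductive group acting on a smooth complex variety $U$ with a projective
good quotient $U \git H$. An example is the stack $\cM_G(X)$ of semistable
principal $G$--bundles over $X$, whose good quotient is the coarse moduli space
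$M_G(X)$. Two stacks are \emph{homeomorphic} if their underlying topological
stacks are equivalent.

\begin{theorem} \label{mainthm}
Let $G$ be a simply connected simple complex group of rank $\geq 3$, and let
$X_0$ be a compact Riemann surface of genus $g \geq 4$. Let $\cY$ be a projective
quotient stack with good quotient $Y$. If $\cY$ is homeomorphic to $\cM_G(X_0)$,
then $Y$ is isomorphic to $M_G(X)$ for a compact Riemann surface $X$ of genus $g$.
\end{theorem}

The surface $X$ is unique by \cite{BH}, and the stacks $\cM_G(X)$ of a given genus
are all homeomorphic by Lemma \ref{lemma:family}. So $X \mapsto M_G(X)$ is a
bijection from isomorphism classes of curves of genus $g$ onto isomorphism
classes of projective varieties that have a quotient presentation of this
topological type. The Torelli theorem is its injectivity, and Theorem
\ref{mainthm} is its surjectivity. The case $G = \SL_r$ covers vector bundles of
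rank $r \geq 4$ with trivial determinant.

The statement is analogous to the characterization of projective space by
Hirzebruch--Kodaira \cite{HK} and Yau \cite{Ya}. We do not assume that $Y$ is
Fano, or that it is a deformation of a moduli space. For deformations, Lemma
\ref{lemma:family} gives the following consequence.

\begin{corollary} \label{maincor}
Let $G$ and $X_0$ be as above. Let $U \to B$ be a smooth $H$--invariant morphism
to a smooth connected variety, with $H$ reductive and with a good quotient
$U \git H$ projective over $B$. If one fiber of $[U/H]$ is isomorphic to
$\cM_G(X_0)$, then every fiber of $U \git H$ is isomorphic to $M_G(X)$ for some
smooth curve $X$.
\end{corollary}

Our method does not cover groups of rank $\leq 2$ or genus $\leq 3$. It identifies
the variety $Y$; we do not prove that the stacks are isomorphic.

Like \cite{BH}, the proof finds an abelian variety in the singular locus. The
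difficulty is that no curve is given, so one has to be constructed. The normal
sheaf of the torus-fixed locus splits according to the roots of $G$. The Atiyah
class provides a bracket between the summands, and on a subsystem of type $A_2$
this bracket gives a multiplication with unit on their Fourier--Mukai transform.
We show that the transform is then the structure sheaf of a curve $X$. Next we
identify the formal neighborhood of the fixed locus with the one in $\cM_G(X)$,
and we extend this identification by means of conformal blocks.

Several ideas are borrowed. Recovering a ring from a root grading is modeled on
the theory of root-graded Lie algebras \cite{BM}. The transform of Picard sheaves
is due to Mukai \cite{Mu}; it is combined with Matsusaka's criterion in
\cite{LMS}, under the assumption that the transform is a sheaf. Transforms of
algebras supported on the diagonal appear in \cite{PR}, and related
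noncommutative structures on Jacobians in \cite{PT}. The slope argument in Step 1
of Section \ref{sec:proof} follows the pattern of algebraization proofs such as
\cite{Bo}.

Section \ref{sec:sheaves} contains a criterion for an abelian variety to be a
product of Jacobians. Section \ref{sec:moduli} recalls what we need about quotient
stacks and about $\cM_G(X)$, and computes some cohomology groups. In Section
\ref{sec:torus} we study the torus-fixed locus of $\cY$ and construct the curve.
Section \ref{sec:proof} completes the proof of Theorem \ref{mainthm}.

\section{Some sheaves on abelian varieties} \label{sec:sheaves}
Let $A$ be an abelian variety of dimension $g \geq 4$, and let $P_a$ be the line
bundle on its dual $\Ahat$ given by $a \in A$. We use the Fourier--Mukai
equivalence $\FM: D^b(\Ahat) \to D^b(A)$ of \cite{Mu}; the derived fiber of
$\FM(\cF)$ at $a$ is $R\Gamma(\cF \otimes P_a)$. Sheaves of finite length
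correspond to homogeneous bundles, which are the iterated extensions of line
bundles in $\Pic^0$. Those supported at the origin correspond to unipotent bundles.

Let $Z$ be a smooth closed subset of codimension $g$ in a smooth variety. We call
a sheaf $\cN$ \emph{Koszul along $Z$} if it is locally free outside $Z$, and near
each point of $Z$ it is the cokernel of a map $\cO \to \cO^g$ whose entries
generate the ideal of $Z$. Such a sheaf is reflexive of rank $g-1$. The sheaf
$\cL = \mathcal{T}or_1(\cN, \cO_Z)$ is a line bundle on $Z$, and $\cN|_Z$ is the
tensor product of $\cL$ with the normal bundle.

Suppose that $\cN$ is Koszul along $0 \in A$, and write $\cN = \FM(\cR)[1]$. Then
$H^q(\cR \otimes P_a) = 0$ for $q \neq 1$, except that $H^0(\cR) = \bbC$. A
generator
\begin{equation*}
  u: \cO_{\Ahat} \longrightarrow \cR
\end{equation*}
corresponds near $0 \in A$ to the projection of the Koszul complex
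$\FM(\cO) = \bbC_0[-g]$ onto its first two terms. So $u$ is bijective on $H^0$ and
on $H^1$.

A principal polarization $\theta$ of $A$ induces one on $\Ahat$. A \emph{tree
curve} is a connected reduced curve $X \subset \Ahat$ with smooth components $C_i$
such that $\prod J(C_i) \to \Ahat$ is an isomorphism of polarized abelian
varieties. Each $C_i$ lies in a translate of its own factor. Hence the components
form no cycle, and those through a given point have independent tangent
directions. In particular $\chi(\cO_X) = 1-g$ and $A = \Pic^0(X)$.

\begin{proposition} \label{prop:criterion}
Let $\cN = \FM(\cR)[1]$ be Koszul along $0$, and suppose that $c_1(\cN) = \theta$
is a principal polarization. Let $S$ be the support of $\cH^0(\cR)$, and let
$p_i: \widetilde{S}_i \to S_i$ be resolutions of its irreducible components.
Assume the following.
\begin{itemize}
 \item[a)] All sheaves $\cH^q(\cR)$ are supported in $S$.
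 \item[b)] There are $\bbC$--linear sheaf maps
  $t_i: \cH^0(\cR) \to p_{i*}\cO_{\widetilde{S}_i}$ with $t_i(fu) = p_i^*f$ for
  all local functions $f$.
\end{itemize}
Then $\cR \cong \cO_X$ for a tree curve $X$.
\end{proposition}
\begin{proof}
Put $V = H^1(\Ahat, \cO)$ and $\cR' = \tau_{\leq 0}\cR$. The map $u$ lifts to
$\cR'$, and $H^1(\cR') \to H^1(\cR)$ is injective over every open set. So
$u: V \to H^1(\cR')$ is bijective. By (b), the pullback $p_i^*$ factors as
\begin{equation} \label{eq:trace}
  H^j(\cO) \stackrel{u}{\longrightarrow} H^j(\cR') \longrightarrow
  H^j(\widetilde{S}_i, \cO)
\end{equation}
over every open neighborhood of $S_i$.

The section $u$ is nonzero on each connected component of $S$, so $H^0(\cR)=\bbC$
implies that $S$ is connected. If $S$ lay in a translate of a proper abelian
subvariety, then $\cR \otimes P_a \cong \cR$ for some $a \neq 0$, which is false.
So $S - S$ generates $\Ahat$.

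Group the components of $S$ by the equivalence relation generated by meeting in
positive dimension. Let $Z_1, \ldots, Z_m$ be the unions of the classes, and let
$B_j \subseteq \Ahat$ be generated by $Z_j - Z_j$. We claim that the injection
\begin{equation} \label{eq:clusters}
  V \longrightarrow \bigoplus\nolimits_j H^1(B_j, \cO)
\end{equation}
is bijective. As $\cR'$ is supported in $S$, the map $u$ factors through
$\cO_{\Sigma}$, where $\Sigma$ is a union of thickenings $\Sigma_j$ of the $Z_j$.
The cokernel of $\cO_{\Sigma} \hookrightarrow \bigoplus \cO_{\Sigma_j}$ has finite
length. Hence, given $\xi_1, \ldots, \xi_m \in V$, some class in
$H^1(\cO_{\Sigma})$ restricts to $\xi_j$ on $\Sigma_j$ for all $j$. Its image in
$H^1(\cR')$ is $u(\xi)$ for some $\xi \in V$. By \eqref{eq:trace}, $\xi - \xi_j$
vanishes on $\widetilde{S}_i$ whenever $S_i \subseteq Z_j$, and therefore on
$B_j$. This proves the claim.

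We show next that $\dim S = 1$. Otherwise we may assume that $Z_1$ has a component
of dimension $\geq 2$, and then all its components have dimension $\geq 2$. Let
$q: \Ahat \to \Ahat_1$ be the quotient by $\sum_{j>1} B_j$, let $A_1 \subseteq A$
be its dual, and put $V_1 = H^1(\Ahat_1, \cO) \subseteq V$. By
\eqref{eq:clusters}, $B_1 \to \Ahat_1$ is an isogeny. Put $\cR_1 = Rq_*\cR$ and
$\cR_1' = \tau_{\leq 0}\cR_1$. There are natural maps
$\cO \to \cR_1' \to Rq_*\cR'$. A class in $H^1(\cR_1') \subseteq H^1(\cR) = V$
vanishes near every fiber of $q$, and so by \eqref{eq:trace} it vanishes on $B_j$
for $j>1$. Thus $H^1(\cR_1') = V_1$.

For very general $a \in V_1$, the sequence of cup products
\begin{equation} \label{eq:derivative}
  H^0(\cR_1') \stackrel{a}{\longrightarrow} H^1(\cR_1')
  \stackrel{a}{\longrightarrow} H^2(\cR_1')
\end{equation}
is exact. Indeed, if $\xi$ is in the kernel of the second map, then
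$a \wedge \xi = 0$ on each $\widetilde{S}_i$ by \eqref{eq:trace}. Let
$S_i \subseteq Z_1$. There are at most countably many fibrations of
$\widetilde{S}_i$ over curves of genus $\geq 2$, and $a$ comes from none of them
because $\dim q(S_i) \geq 2$. The Castelnuovo--de Franchis theorem, applied to the
conjugate holomorphic forms, gives $\xi = c_i a$ on $\widetilde{S}_i$ for a
constant $c_i$. If two components meet in a curve, then $a$ is nonzero on that
curve, and their constants agree. Hence $\xi \in \bbC a$.

The sequence \eqref{eq:derivative} is the derivative of the complex $\FM(\cR_1')$
at $0$ in the direction $a$. As in \cite{GL}, its exactness and the semicontinuity
of ranks give $H^1(\cR_1' \otimes P_b) = 0$ for general $b \in A_1$. So
$H^1(\cR_1 \otimes P_b)$ injects into $H^0(\cH^1(\cR_1) \otimes P_b)$, and hence
into $H^0(\cQ \otimes P_b)$ for a suitable quotient $\cQ$ of $\cH^1(\cR_1)$ of
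finite length. The natural map
\begin{equation*}
  \cN|_{A_1} \longrightarrow \FM(\cQ)
\end{equation*}
is therefore generically injective. Its source is torsion-free, as
$\dim A_1 \geq 2$, and has ample determinant. Its target is semistable of degree
$0$. This contradiction proves $\dim S = 1$.

Writing $\cH^q = \cH^q(\cR)$, we now have exact sequences
\begin{equation*}
  0 \to H^1(\cH^{q-1} \otimes P_a) \to H^q(\cR \otimes P_a)
    \to H^0(\cH^q \otimes P_a) \to 0.
\end{equation*}
They show that $\cH^q \otimes P_a$ is acyclic for $a \neq 0$ and $q \neq 0,1$. The
same holds for $q = 1$: we have $H^1(\cH^1 \otimes P_a) = 0$ for all $a$, and
$H^0(\cH^1) = 0$ because $H^1(\cR') = H^1(\cR)$, so $\chi(\cH^1) = 0$. For
$q \neq 0$, the sheaf $\cH^q$ is thus a unipotent bundle supported on a curve,
hence zero.

So $\cR$ is a sheaf, and it is pure since $H^0(\cR \otimes P_a) = 0$ for
$a \neq 0$. As $c_1(\cN) = \theta$, its cycle has the minimal class
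$\theta^{g-1}/(g-1)!$. The Matsusaka--Ran criterion \cite{Ran} says that an
effective generating $1$--cycle of this class is reduced with smooth components,
and that $\Ahat$ is the polarized product of their Jacobians. Hence $X = S$ is a
tree curve. The injection $u: \cO_X \to \cR$ is bijective because both sheaves
have Euler characteristic $1-g$.
\end{proof}

\begin{lemma} \label{lemma:unipotent}
Let $B \neq 0$ be an abelian variety, and let $\cN$ be a sheaf on $A \times B$
which is Koszul along $F \times B$ for a finite set $0 \in F \subset A$. Suppose
that $c_1(\cN)$ is pulled back from $A$, and that $\ch_2(\cN) = 0$ in rational
cohomology. After a twist by an element of $\Pic^0(B)$, the line bundle $\cL$ is
trivial on $0 \times B$, and $\cN$ is the transform, relative to $A$, of a
coherent sheaf on $A \times \widehat{B}$ with support $A \times 0$.
\end{lemma}
\begin{proof}
The derived restriction of $\cN$ to $0 \times B$ has cohomology sheaves $\cL$ and
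$\cL^{\oplus g}$. So $c_1(\cL) = 0$ there, and we twist to make $\cL$ trivial.

Let $D \subseteq B$ be a smooth complete intersection curve, and let $\xi$ be a
line bundle on $D$ without cohomology. The direct image of
$\cN|_{A \times D} \otimes \xi$ on $A$ is acyclic at $0$. Its determinant has
$c_1 = 0$ by Grothendieck--Riemann--Roch, so its theta divisor is empty. Thus
$\cN_a|_D \otimes \xi$ is acyclic for every $a \notin F$, where
$\cN_a = \cN|_{a \times B}$. In particular $\cN_a$ is semistable. Since $c_1$ and
$\ch_2$ vanish, it is an iterated extension of flat unitary bundles
\cite[Theorem 2]{Si}, hence of line bundles $P \in \Pic^0(B)$. Each
$P|_D \otimes \xi$ is acyclic for all such $\xi$. So translation by $P|_D$
preserves the theta divisor of $D$, which forces $P$ to be trivial.

The bundles $\cN_a$ are therefore unipotent, and the lemma holds over
$A \setminus F$. The sheaf obtained there is $\cN_0 = \cN|_{A \times 0}$ with an
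action of an Artinian quotient of $\cO_{\widehat{B},0}$. This action extends over
$F$ because $\cN_0$ is reflexive. The transform of the extension is locally a
pullback of $\cN_0$. So it is reflexive, and equals $\cN$.
\end{proof}

In this situation, the linear coordinates $\lambda \in H^1(B, \cO)^*$ on the formal
group of $\widehat{B}$ act on $\cN$ by commuting nilpotent endomorphisms
$\nu(\lambda)$. On each $\cN_a$ with $a \notin F$ they have constant rank, and
they are intrinsic to this unipotent bundle. They define a finite filtration of
$\cN$ whose quotients are pulled back from $A$. If $B' \subseteq B$ is an abelian
subvariety and $\nu$ vanishes on $H^1(B', \cO)^*$, then $\cN$ is pulled back from
$A \times B/B'$.

\section{Moduli stacks of principal bundles} \label{sec:moduli}
Let $\cY = [U/H]$ be a projective quotient stack. A homeomorphism to $[U'/H']$ is
given by a space with commuting actions of $H$ and $H'$ which is an equivariant
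principal $H'$--bundle over $U$ and an equivariant principal $H$--bundle over $U'$.
It induces a homeomorphism of good quotients, since these are the maximal Hausdorff
quotients; cf. \cite{Ne}. Near a closed point with automorphism group $R$, the
stack $\cY$ is \'etale-locally $[V/R]$ for a representation $V$ \cite{Lu1}.

Let $y_0 \in U$ be fixed by a torus $S \subseteq H$. We write $\cY^S$ for the
component of $[U^S/Z_H(S)]$ through $y_0$. It is smooth, and its good quotient is
finite over that of $\cY$ by \cite{Lu2}. Let $S_c \subset S$ be the maximal compact
subgroup. Nearby homomorphisms $S_c \to H$ are conjugate, so $\cY^S$ is
topologically a component of the stack of pairs $(y, S_c \to \Aut(y))$. Hence
homeomorphisms lift to these fixed stacks.

The tangent complex $\bbT$ of $\cY$ is $\mathfrak{h} \otimes \cO_U \to T_U$, in
degrees $-1$ and $0$. Its Atiyah class is an antisymmetric bracket
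\begin{equation} \label{eq:bracket}
  \mu: \bbT[-1] \otimes \bbT[-1] \longrightarrow \bbT[-1];
\end{equation}
see \cite{Ka, He}. On the derived fiber at $y$, it induces the action of
$H^{-1}(\bbT_y) = \operatorname{Lie} \Aut(y)$ on $H^*(\bbT_y)$.

\begin{lemma} \label{lemma:family}
For a family $U \to B$ as in Corollary \ref{maincor}, all fibers of $[U/H]$ are
homeomorphic.
\end{lemma}
\begin{proof}
Over an affine open subset of $U \git H$, the tangent map of $U \to B$ has an
equivariant splitting, as $H$ is reductive. Using a partition of unity on
$U \git H$, we lift any compactly supported smooth vector field on $B$ to an
$H$--invariant one on $U$. The existence time of its flow is $H$--invariant and
lower semicontinuous. An invariant open neighborhood of a closed orbit contains the
preimage of a neighborhood in $U \git H$. So this time is locally bounded below on
$U \git H$, and the flow is complete by properness. Such flows identify the fibers.
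\end{proof}

From now on $G$ is simply connected and simple of rank $\ell \geq 3$, with maximal
torus $T$, root system $\Phi$, Weyl group $W$ and cocharacter lattice $\Lambda$.
For an abelian variety $A$ of dimension $g$ we put $A_T = A \otimes \Lambda$. Each
character $\chi$ of $T$ gives a homomorphism $\chi: A_T \to A$. Since coroots are
primitive, the fixed locus of a reflection $s_{\alpha}$ in $A_T$ is $\ker \alpha$.
Let $A^{\circ} \subset A_T$ be the locus where $W$ acts freely; its complement has
codimension $g$. We identify sheaves of a single weight on $A_T \times BT$ with
sheaves on $A_T$.

Let $X$ be a smooth curve of genus $g \geq 4$, with Jacobian $(A, \theta)$. The
stack $\cM = \cM_G(X)$ is a projective quotient stack \cite{Ra}, and its
construction works in families of curves. We take the trivial bundle as base point.
Then $\cM^S$ is the stack of topologically trivial semistable bundles for the
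centralizer of $S$ in $G$. We use the following standard facts.

\begin{itemize}
\item[(M1)] A power of $\det \bbT$ descends to an ample line bundle on the good
 quotient $M$. Its class spans $H^2(M, \bbQ) = H^2(\cM, \bbQ)$ \cite{AB, KN}.
\item[(M2)] We have $\cM^T = A_T \times BT$. The nonzero weights of $\bbT$ on it are
 the roots. The part of weight $\alpha$ is $\alpha^*\cN$, where
 $\cN = \FM(\cO_X)[1]$ has total Chern class $e^{\theta}$.
\item[(M3)] Let $\gamma$ be a root whose kernel $S \subset T$ is connected, and let
 $M^S$ be the good quotient of $\cM^S$. Outside closed subsets of codimension
 $\geq 2$ in both, $\cM^S \to M^S$ is an $S$--gerbe over a smooth variety. The
 Albanese map $\pi: M^S \to B = A_T/\gamma^{\vee}(A)$ has connected fibers and
 relative dimension $n = 3g-3$. An anticanonical power $\Theta$ on $M^S$ is a
 $\pi$--ample line bundle with $c_1(\Theta)^{n+1} = 0$, and
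 \begin{equation*}
   H^2(M^S, \bbQ) = \bbQ\, c_1(\Theta) \oplus \pi^* H^2(B, \bbQ).
 \end{equation*}
 The group $H^2(\cM^S, \bbQ)$ injects into $H^2(A_T \times BT, \bbQ)$. It is the
 direct sum of $H^2(M^S, \bbQ)$ and the rational characters that vanish on
 $\gamma^{\vee}$.
\end{itemize}
For (M3), note that the centralizer of $S$ is isogenous to $\SL_2 \times S$. So
$\pi$ is a fibration with fiber $M_{\SL_2}(X)$ that an isogeny trivializes, and the
cohomology of the stack is given by \cite{AB}.

The next lemma holds for any abelian variety $A$ of dimension $g \geq 4$. Tensor
products and duals on $A_T$ are derived.

\begin{lemma} \label{lemma:cohomology}
Let $\cF_1, \ldots, \cF_k$ be pure sheaves on $\Ahat$ whose supports $X_i$ are
curves. Let $\chi_i$ be characters of $T$, and $z \in \Pic^0(A_T)$. Put
\begin{equation*}
  \cE = z \otimes \bigotimes\nolimits_i \chi_i^* \FM(\cF_i), \qquad
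  f(x_1, \ldots, x_k) = z + \sum\nolimits_i \chi_i \otimes x_i \in \Pic^0(A_T).
\end{equation*}
Suppose that the scheme $Z = f^{-1}(0)$ has codimension $\geq c$ in $\prod X_i$.
\begin{itemize}
 \item[i)] $H^j(\cE) = 0$ for $j < c$, and
  $H^c(\cE) = H^0(\mathcal{E}xt^c(\cO_Z, \boxtimes \cF_i))$, with
  $\mathcal{E}xt$ taken on $\prod X_i$.
 \item[ii)] $H^j(A_T, \cE) \to H^j(A^{\circ}, \cE)$ is bijective for $j \leq 2$ and
  injective for $j = 3$.
\end{itemize}
\end{lemma}
\begin{proof}
Integrating the Poincar\'e bundle over $A_T$ first, we get
\begin{equation*}
  R\Gamma(\cE) = R\Gamma\big( \textstyle\prod X_i,\;
  \boxtimes \cF_i \otimes Lf^* \bbC_0[-g\ell] \big).
\end{equation*}
The complex on the right is locally the Koszul cochain complex of the equations of
$Z$ on the Cohen--Macaulay sheaf $\boxtimes \cF_i$. Its cohomology sheaves vanish
below degree $c$, and the one in degree $c$ is the stated $\mathcal{E}xt^c$. For
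(ii), $\cE$ is locally a complex of free modules in degrees $\geq 0$. So its local
cohomology along a set of codimension $\geq 4$ vanishes in degrees $< 4$.
\end{proof}

The lemma also applies to duals, because
$(\FM(\cF)[1])^{\vee} = (-1)^*\FM(\cF^D)$, where $\cF^D$ is the Serre dual of
$\cF$ on its support.

\begin{corollary} \label{cor:cohomology}
Let $X$ be smooth, and put $\cN_{\beta} = \beta^*\FM(\cO_X)[1]$. For roots
$\beta_1, \ldots, \beta_k$ with sum $0$, put
\begin{equation*}
  \cE = \cN_{\beta_1}^{\vee} \otimes \cdots \otimes \cN_{\beta_k}^{\vee}, \qquad
  \cE' = \cN_{\beta_1}^{\vee} \otimes \cdots \otimes \cN_{\beta_{k-1}}^{\vee}
  \otimes \cN_{-\beta_k}.
\end{equation*}
\begin{itemize}
 \item[i)] $H^1(\cE) = 0$ for $k \geq 3$. For $k = 2$, this group has dimension $g$
  and is pulled back from $A$.
 \item[ii)] For $k = 3$ and $z \in \Pic^0(A_T)$, the group $H^1(\cE' \otimes z)$
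  has dimension $1$ if $z$ is trivial, and vanishes otherwise.
 \item[iii)] Let $k \geq 4$. Then $H^j(\cE') = 0$ for $j \leq 0$. Moreover
  $H^1(\cE') = 0$ unless $k = 4$ and the roots form two opposite pairs. If these
  pairs are different, then $\dim H^1(\cE') = g$.
\end{itemize}
\end{corollary}
\begin{proof}
We apply the lemma to $\cE$ and $\cE'[-1]$. Consider a component of $Z$ of
codimension $c \leq 2$. At its general point $df$ has rank $\leq c$. The image of
$df$ is spanned by the tensors $\beta_i \otimes \kappa_i$, where $\kappa_i$ is the
tangent line to $X$ at $x_i$. Recall that $x_i \mapsto \kappa_i$ is the canonical
map, which is finite with nondegenerate image.

If all $\beta_i$ agree up to sign, then the $\kappa_i$ span a space of dimension
$\leq c$, and such a space contains only finitely many tangent lines. So the
component has dimension $\leq c$, and $k \leq 2c$. Otherwise $c = 2$, and we may
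assume that $\beta_1, \beta_2$ are independent. If $\kappa_1 = \kappa_2$, then all
$\kappa_i$ agree, the component is a curve, and $k = 3$. If
$\kappa_1 \neq \kappa_2$, then every $\beta_i \otimes \kappa_i$ is proportional to
one of the first two. Then the component has dimension $\leq 2$, so $k = 4$ and the
roots form two opposite pairs. This gives the vanishing statements in (i) and (iii).

In the remaining cases, the equations of $Z$ confine certain differences
$x_i - x_j$ to finite sets. No nonzero translation preserves $X$. So in the relevant
codimension, $Z$ has a component only if $z$ is trivial, and this component is a
smooth diagonal, disjoint from the rest of $Z$. The sheaf $\mathcal{E}xt^c$ on it is
$K_X$ in (i), $\cO_X$ in (ii), and $K_X \boxtimes \cO_X$ in (iii). The same
computation on $A$ gives the last assertion of (i).
\end{proof}

\section{The torus-fixed locus} \label{sec:torus}
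Let $h: \cM_G(X_0) \to \cY$ be a homeomorphism as in Theorem \ref{mainthm}, and let
$y_0$ be the image of the trivial bundle. The induced isomorphism of Lie groups
$G \to \Aut(y_0)$ is holomorphic or antiholomorphic, since $\fg$ is simple.
Replacing $X_0$ by its complex conjugate if necessary, we assume that it is
holomorphic, and we identify the two groups. Put $\cA = \cY^T$.

\begin{proposition} \label{prop:topology}
There are a principally polarized abelian variety $(A, \theta)$ of dimension $g$
and an isomorphism $\cA \cong A_T \times BT$ with the following properties.
\begin{itemize}
 \item[i)] $W$ acts on $A_T$ through $\Lambda$. The points of
  $\cA^{\circ} = A^{\circ} \times BT$ have automorphism group $T$ in $\cY$.
 \item[ii)] The nonzero weights of $\bbT|_{\cA}$ are the roots. The part of weight
  $\alpha$ is a sheaf $\cN_{\alpha}$ which is Koszul along $\ker \alpha$, with
  $c_1(\cN_{\alpha}) = \alpha^*\theta$ and $\ch_2(\cN_{\alpha}) = 0$.
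 \item[iii)] The map $h$ preserves $c_1(\det \bbT)$ in rational cohomology, and
  {\rm (M1)} and {\rm (M3)} hold for $\cY$.
\end{itemize}
\end{proposition}
\begin{proof}
By (M2), all automorphism groups of $\cA$ equal $T$. So $\cA$ is a $T$--gerbe over
a smooth projective variety homeomorphic to $J(X_0) \otimes \Lambda$. The Albanese
map of this variety is bijective on integral cohomology. It is therefore finite of
degree one, hence an isomorphism; cf. \cite{Ca}. The complex structure on
$H_1(X_0, \mathbb{R}) \otimes \Lambda$ commutes with $W$, whose action on $\Lambda$
is absolutely irreducible. So the variety is $A_T$ for an abelian variety $A$ with
the same lattice as $J(X_0)$. Since $h$ commutes with $W$, it preserves
$A^{\circ}$ and each $\ker \alpha$, and (i) follows.

Let $\theta \in H^2(A, \bbZ)$ be the theta class of $X_0$. By (M1), $h$ matches an
ample class on $Y$ with $\epsilon$ times an ample class on $M_G(X_0)$, where
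$\epsilon = \pm 1$. The latter restricts to a positive multiple of
$\sum_{\alpha} \alpha^*\theta$. Hence $\epsilon\theta$ is a principal polarization
of $A$.

For a closed subgroup $\Gamma \subseteq T_c$, the rank of $\bbT^{\Gamma}$ is the
dimension of the $\Gamma$--fixed stack, so $h$ preserves it. These ranks determine
the virtual weights of $\bbT|_{\cA}$ up to sign. Using the symmetry under $W$, we
find rank $g-1$ for each root and rank $0$ for every other nonzero weight. As $h$
also preserves automorphism groups, the nonzero weights of $H^{-1}(\bbT_a)$ are the
roots $\alpha$ with $\alpha(a) = 0$, each occurring once. So only roots occur, and
$\cN_{\alpha}$ is a vector bundle outside $\ker \alpha$. The points of $\cA$ are
closed in $\cY$. In a slice $[V/R]$ at a point of $\ker \alpha$, the complex
$\cN_{\alpha}$ is $\cO \to V_{\alpha} \otimes \cO$ on $V^T$, given by the linear map
$v \mapsto e_{\alpha}v$. Here $\dim V_{\alpha} = g$, and the zero locus has
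codimension $g$. So $\cN_{\alpha}$ is Koszul.

Fix $\alpha$, and let $S \subset T$ be the identity component of its kernel. Along
$\cA^{\circ}$, the stack $\cY^S$ is locally
$[V^T \times V_{\alpha} \times V_{-\alpha}/T]$. At each $a$, the map $h$ induces a
continuous automorphism $\varphi_a$ of $T$. It depends continuously on $a$, and
$\varphi_0$ is the identity. It preserves $S$, the identity component of the generic
automorphism group of $\cY^S$. So $\varphi_a$ preserves the orientations of $T$ and
$S$, and the condition $|\alpha(t)| < 1$. The branch $V^T \times V_{\alpha}$
consists of the points that stay near $\cA^{\circ}$ under iteration of such an
element $t$. Thus $h$ preserves the germ of this branch, and likewise that of
$V^T \times V_{-\alpha}$.

It follows that $h$ preserves the Thom classes of the branches up to sign, and
hence the Euler classes of $\cN_{\pm\alpha}$ in
$H^{2g-2}(\cA^{\circ}) = H^{2g-2}(\cA)$. In the topological splitting of the gerbe
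given by $h$, the Euler class of $\cN_{\alpha}$ is
$\sum_i c_i(\cN_{\alpha})\, \alpha^{g-1-i}$. The term $i = 0$ shows that the sign is
positive. The terms $i = 1, 2$ give $c_1 = \alpha^*\theta$ and $\ch_2 = 0$.

Since the Thom classes are preserved, $h$ has the same orientation sign on $\cY^S$
as on $\cA$. It preserves the orientations of $S$ and $T$, so it has the same sign
on the good quotients $Y^S$ and $A_T$. Top powers of ample classes show that these
signs are $\epsilon^{\dim Y^S}$ and $\epsilon^{\dim A_T}$. The difference of the
dimensions is $2g-3$, which is odd. Hence $\epsilon = 1$.

The line bundle $\det \cN_{\alpha}$ on $\cA$ has class
$(g-1)\alpha + \alpha^*\theta$. So every character, viewed in $H^2(\cA, \bbZ)$, has
an algebraic multiple, and is itself algebraic by the Kummer sequence. This makes
the splitting $\cA \cong A_T \times BT$ algebraic, and proves (ii).

By (ii), $h$ preserves the first Chern classes of $\cY$ and $\cY^S$, as these can be
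compared on $\cA$. They therefore come from the good quotients, so powers of the
determinant bundles descend by Kempf's lemma \cite[Th\'eor\`eme 2.3]{DN}. The
statements on cohomology, dimensions and automorphism groups in (M1) and (M3) are
transported by $h$, and ampleness follows from $\epsilon = 1$. The variety $Y^S$
has rational singularities, so $H^1(Y^S, \bbZ)$ identifies its Albanese variety with
$B$. Finally, $A_T \to B$ has connected fibers, so it induces a section of the
finite part of the Stein factorization of $\pi$. Hence $\pi$ has connected fibers.
\end{proof}

Whenever $\beta$, $\delta$ and $\beta + \delta$ are roots, the bracket
\eqref{eq:bracket} has a component
\begin{equation*}
  \mu_{\beta\delta}: \cN_{\beta} \otimes \cN_{\delta} \longrightarrow
  \cN_{\beta+\delta}[1].
\end{equation*}
Let $\cL_{\delta}$ be the line bundle on $\ker \delta$ attached to the Koszul sheaf
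$\cN_{\delta}$. Its fibers are the root spaces of the automorphism groups.

\begin{lemma} \label{lemma:unit}
After derived restriction to $\ker \delta$, the map
$\cN_{\beta} \otimes \cL_{\delta} \to \cN_{\beta+\delta}$ induced by
$\mu_{\beta\delta}$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $a \in \ker \delta$. The sum of the spaces $H^j(\cN_{\beta+m\delta}|_a)$ over the
$\delta$--string through $\beta$ is a representation of $\mathfrak{sl}_2$. Its weight
spaces all have the same dimension, because $(\beta + m\delta)(a) = \beta(a)$. So
$e_{\delta}$ is bijective between consecutive ones.
\end{proof}

Let $\chi$ be the primitive character of which $\beta$ is a positive multiple. We
split $A_T = A \times \ker \chi$ and apply Lemma \ref{lemma:unipotent}. It gives a
twist $\cN_{\beta}'$ of $\cN_{\beta}$ by an element of $\Pic^0$, with endomorphisms
$\nu(\lambda)$.

\begin{lemma} \label{lemma:descent}
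If $G$ is not of type $A$, then $\cN_{\beta}'$ is a pullback along $\chi$. If
$G = \SL_{\ell+1}$ and $\beta = \varepsilon_i - \varepsilon_j$, then $\cN_{\beta}'$
is a pullback along $(\varepsilon_i, \varepsilon_j): A_T \to A^2$.
\end{lemma}
\begin{proof}
In both cases, the kernel of the stated map is the sum of the $\delta^{\vee}(A)$
over the roots $\delta$ orthogonal to $\beta$. So it suffices to show
$\nu(\lambda) = 0$ if $s_{\delta}\lambda = -\lambda$ for such a root.

The action of $W$ gives an isomorphism between $s_{\delta}^*\cN_{\beta}'$ and a twist
of $\cN_{\beta}'$ by a line bundle. This line bundle is trivial on the fibers of
$\chi$, by unipotence. The isomorphism therefore carries $s_{\delta}^*\nu(\lambda)$ to
$-\nu(\lambda)$. Now restrict to $\beta^{\vee}(A)$, which $s_{\delta}$ fixes
pointwise. The stalk at $0$ is the module $N = \cO^g/\cO(x_1, \ldots, x_g)$, and an
automorphism of $N$ conjugates $\nu(\lambda)$ to $-\nu(\lambda)$. Every automorphism
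of $N$ acts on $N/\mathfrak{m}N$ by a scalar, as it preserves the relation. So it acts
by a scalar on the associated graded module, and conjugation preserves leading terms.
Hence $\nu(\lambda)$ vanishes on $\beta^{\vee}(A)$. This subvariety meets all fibers
of $\chi$, so $\nu(\lambda) = 0$.
\end{proof}

Since $\ell \geq 3$, we can fix simple roots $\alpha, \gamma$ that span a subsystem
of type $A_2$. Pairing with the coroots of $\alpha$, $\gamma$ and a third adjacent
simple root shows that $(\alpha, \gamma): \Lambda \to \bbZ^2$ is surjective.

\begin{proposition} \label{prop:curve}
There is a tree curve $X \subset \Ahat$ such that, with $\cN = \FM(\cO_X)[1]$, we have
$\cN_{\beta} \cong \beta^*\cN \otimes z_{\beta}$ for all roots $\beta$ and suitable
$z_{\beta} \in \Pic^0(A_T)$.
\end{proposition}
\begin{proof}
The bracket maps $\cN_{\alpha}' \otimes \cN_{\gamma}'$ to
$\cN_{\alpha+\gamma}' \otimes z[1]$ for some $z \in \Pic^0(A_T)$. By Lemma
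\ref{lemma:unit}, $z$ is trivial on $\ker \alpha \cap \ker \gamma$. So it is a product
of pullbacks along $\alpha$ and $\gamma$, which we absorb into $\cN_{\alpha}'$ and
$\cN_{\gamma}'$.

By Lemma \ref{lemma:descent}, there is a homomorphism $A^3 \to A_T$ on which
$\alpha = x_1 - x_2$ and $\gamma = x_2 - x_3$, and under which these three sheaves
become pullbacks of sheaves $\cN_{12}$, $\cN_{23}$, $\cN_{13}$ on the corresponding
copies of $A^2$. In type $A$ we take a section of
$(\varepsilon_1, \varepsilon_2, \varepsilon_3)$. Otherwise we compose $A^3 \to A^2$
with a section of $(\alpha, \gamma)$.

View $\cP_{ij} = \cN_{ij}[g-1]$ as integral kernels on $A$, with composition $\circ$.
By duality for $\mathrm{pr}_{13}: A^3 \to A^2$, the bracket gives a map
$m: \cP_{12} \circ \cP_{23} \to \cP_{13}$. By duality for the diagonal, the
trivializations of the line bundles $\cL$ give maps $u_{ij}: \cO_{\Delta} \to \cP_{ij}$.
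Duality is compatible with composition. So, up to nonzero constants,
\begin{equation*}
  m(-, u_{23}): \cP_{12} \to \cP_{13} \qquad\text{and}\qquad
  m(u_{12}, -): \cP_{23} \to \cP_{13}
\end{equation*}
are the isomorphisms of Lemma \ref{lemma:unit} on $x_2 = x_3$ and on $x_1 = x_2$. We
use them to identify the three kernels. We obtain one kernel with a multiplication
for which $m(u_{12}, u_{23})$ is a two-sided unit. Associativity will not be needed.

Conjugation by $\FM$ gives a kernel $\widetilde{\cR}$ on $\Ahat \times \Ahat$ with a
unital multiplication. It is supported on the diagonal as a set, because $\cN_{13}$
is filtered by pullbacks along $x_1 - x_3$. Its direct image $\cR$ on the first factor
satisfies
\begin{equation*}
  \FM(\cR)[1] = \cN_{13}|_{A \times 0} =: \cN.
\end{equation*}
This sheaf is Koszul along $0$ with $c_1 = \theta$, and the unit gives the generator
$u$ of $H^0(\cR)$.

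The sheaves $\cH^q = \cH^q(\cR)$ are thus $\cO_{\Ahat}$--bimodules, on which left and
right multiplication by a function differ by a nilpotent operator. The multiplication
induces bimodule maps $\cH^q \otimes_{\cO} \cH^0 \to \cH^q$, with right unit $u$. This
gives hypothesis (a) of Proposition \ref{prop:criterion}. Right multiplication by a
local section $y$ of $\cH^0$ is linear for the left module structure, so it acts on
$p_i^*\cH^0$. Let $t_i(y)$ be its trace at the generic point, divided by the generic
rank. This function is integral over $\cO_{\widetilde{S}_i}$, hence regular. For
$y = fu$ the operator is right multiplication by $f$, so $t_i(fu) = p_i^*f$. This is
hypothesis (b).

Hence $\cR \cong \cO_X$ for a tree curve $X$. Then $\End(\cN) = \bbC$, so all
$\nu(\lambda)$ vanish and $\cN_{\alpha+\gamma}' \cong (\alpha+\gamma)^*\cN$. Applying
$W$, we get the proposition for all roots of this length.

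For a root $\beta$ of the other length, there is a root $\delta$ such that
$\beta + \delta$ has the length of $\alpha$ and $(\chi, \delta): \Lambda \to \bbZ^2$ is
surjective. Up to $W$, take $(\beta, \delta) = (\varepsilon_1, \varepsilon_2)$ in types
$B_{\ell}$ and $F_4$, and $(2\varepsilon_1, \varepsilon_2 - \varepsilon_1)$ in type
$C_{\ell}$. By Lemma \ref{lemma:descent}, $\cN_{\beta}'$ is determined by its
restriction to a section $A \to \ker \delta$ of $\chi$. Lemma \ref{lemma:unit}
identifies this restriction with that of $\beta^*\cN$, up to $\Pic^0$.
\end{proof}

\section{Reconstructing the moduli space} \label{sec:proof}
We keep the notation of Section \ref{sec:torus}. Theorem \ref{mainthm} follows from
the next statement.

\begin{theorem} \label{thm:main}
The curve $X$ of Proposition \ref{prop:curve} is smooth, and $Y$ is isomorphic to
$M_G(X)$.
\end{theorem}

The proof has five steps. The map from $\cA^{\circ}$ to $\cY$ or $\cY^S$ is an \'etale
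covering of a locally closed substack. By the formal neighborhood of $\cA^{\circ}$ we
mean the corresponding covering of the completion.

\subsection*{Step 1.}
Suppose that $X$ is reducible. We will construct a divisor class that (M3) excludes.

Write $X = C \cup X'$, where the component $C$ meets $X'$ in a single point $p$. There
are at least two choices for $C$, so we may assume that $X'$ has arithmetic genus
$g' \geq 2$. Accordingly $A = \Pic^0(C) \times \Pic^0(X')$ and
$\theta = \theta_C + \theta'$. The sequence
$0 \to \cO_C(-p) \to \cO_X \to \cO_{X'} \to 0$ transforms into
\begin{equation*}
  0 \longrightarrow \cK \longrightarrow \cN \longrightarrow \cQ \longrightarrow 0.
\end{equation*}
Up to $\Pic^0$, the sheaf $\cK$ is the pullback of a Picard bundle on $\Pic^0(C)$,
which is ample \cite{FL}, and $\cQ$ is a pullback from $\Pic^0(X')$. The sheaf $\cQ$
has rank $g'-1 \geq 1$ and $c_1 = \theta'$, and it is locally free outside
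codimension $2$.

Let $S \subset T$ be the kernel of $\gamma$. On $\cY^S$, let $\cV_{\pm}$ be the part of
$\cH^0(\bbT_{\cY}|_{\cY^S})$ of weight $\pm\alpha|_S$. These sheaves are locally free
near $\cA^{\circ}$, and restrict there to
$\cN_{\pm\alpha} \oplus \cN_{\pm(\alpha+\gamma)}$. So the restrictions have subsheaves
$\cK_{\pm}$ and quotients $\cQ_{\pm}$ induced by $\cK$ and $\cQ$. The conormal bundle of
$\cA^{\circ}$ in $\cY^S$ is $\cC = \cN_{\gamma}^{\vee} \oplus \cN_{-\gamma}^{\vee}$.

The obstructions to extending the locally free sheaf $\cK_{\pm}$, with its map to
$\cV_{\pm}$, over the formal neighborhood lie in
\begin{equation*}
  H^1(\cA^{\circ}, \cK_{\pm}^{\vee} \otimes \cQ_{\pm} \otimes \Sym^k \cC),
  \qquad k \geq 1.
\end{equation*}
These groups vanish by Lemma \ref{lemma:cohomology} with $c = 3$. Indeed, on
$C \times X' \times X^k$, the $\alpha$--component of the equation $f = 0$ confines the
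first two coordinates to a finite set, and the $\gamma$--component imposes a further
condition on $X^k$.

Put $\cE = (\cV_+ \otimes \cV_-)^{\vee\vee}$. After removing a subset of codimension
$\geq 2$ from $A^{\circ}$, we obtain on the formal neighborhood an exact sequence of
vector bundles
\begin{equation*}
  0 \longrightarrow \widehat{\cG} \longrightarrow \widehat{\cE} \longrightarrow
  \widehat{\cF} \longrightarrow 0,
\end{equation*}
whose outer terms restrict to a bundle $\cG$ and to $\cF = \cQ_+ \otimes \cQ_-$.

\begin{lemma} \label{lemma:algebraic}
$\widehat{\cG}$ is the completion of a coherent subsheaf of $\cE$.
\end{lemma}
\begin{proof}
Since $S$ acts trivially on $\cE$, it corresponds by (M3) to a reflexive sheaf $E$ on
$Y^S$. Let $E' \subseteq E$ be the saturated subsheaf defined by the rational sections
that map to $0$ in $\widehat{\cF}$. Let $\cE' \subseteq \cE$ be the corresponding
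saturated subsheaf, and put $E'' = E/E'$.

Take a smooth curve $D \subseteq \Pic^0(C)$. Map it to $A_T$ by a cocharacter on which
$\gamma$ vanishes and $\alpha$ does not, followed by a very general translation. Then
$D$ avoids the subsets that we removed. On $D$, the bundles $\cF$, $\cC$ and $\Theta$
are direct sums of line bundles of degree $0$. The bundle $\cG|_D$ is ample, being an
extension of $\cK_+ \otimes \cK_-$, $\cK_+ \otimes \cQ_-$ and $\cQ_+ \otimes \cK_-$.

By generic smoothness, $\cY^S \times_B D$ is smooth. It is connected, so
$Y_D = Y^S \times_B D$ is a normal variety of dimension $n+1$. The projection
$\pi: Y_D \to D$ has a section given by $D \to A_T$. Put
$\cW_k = \pi_*(E'' \otimes \Theta^k|_{Y_D})$. By the definition of $E'$, the direct image
of $E'' \otimes \Theta^k$ on $B$ injects into the formal sections of
$\widehat{\cF} \otimes \Theta^k$. This holds already at some finite order, and hence on
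general fibers. The fibers of $A_T \to B$ are irreducible and $D$ is very general. So
$\cW_k$ injects into the jets of some order of $\widehat{\cF} \otimes \Theta^k$ along the
section. These jets are filtered by line bundles of degree $0$. Therefore
$\deg \cW_k \leq 0$ for all $k$.

On the other hand, asymptotic Riemann--Roch on the normal variety $Y_D$ gives
\begin{equation*}
  \deg \cW_k = \frac{k^n}{n!}\, \Theta^n \cdot c_1(E'') + O(k^{n-1}),
\end{equation*}
because $\Theta^{n+1} = 0$ and $K_{Y_D/D}$ is proportional to $\Theta$. By (M3), $c_1(E'')$
is a combination of $\Theta$ and a class from $B$. So $\Theta^n \cdot c_1(E'')$ is a
positive multiple of the degree of $c_1(E'')$ on the section $D$. We conclude that
\begin{equation*}
  \deg \det \cE'|_D \geq \deg \cE|_D = \deg \cG|_D > 0.
\end{equation*}

Let $r' \leq r$ be the ranks of $\cE'$ and $\cG$. The leading term of
$\det \cE' \to \bigwedge^{r'} \widehat{\cG}$ along $\cA^{\circ}$ gives a nonzero map
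\begin{equation*}
  \det \cE'|_D \longrightarrow
  \big( \det \cG \otimes \textstyle\bigwedge^{r-r'} \cG^{\vee} \otimes \Sym^j \cC \big)|_D
\end{equation*}
for some $j$. As $\cG|_D$ is ample, the inequality above forces $r' = r$. Both
$\widehat{\cE}'$ and $\widehat{\cG}$ are saturated, so they coincide.
\end{proof}

By the lemma, $c_1(\cF)$ is the restriction of a class on $\cY^S$. By (M3), its pullback
along $\gamma^{\vee}: A \to A_T$ is then a multiple of $\theta$. But this pullback is
$8(g'-1)\theta'$. This contradiction shows that $X$ is irreducible, hence smooth.

\subsection*{Step 2.}
From now on $\alpha, \beta, \gamma$ denote arbitrary roots, and $\cM = \cM_G(X)$. If
$\beta + \gamma$ is a root, then $\mu_{\beta\gamma} \neq 0$ by Lemma \ref{lemma:unit}.
So Corollary \ref{cor:cohomology}.ii gives $z_{\beta+\gamma} = z_{\beta} + z_{\gamma}$.
Applied also to $(\beta+\gamma) + (-\beta)$, this gives $z_{-\beta} = -z_{\beta}$. Hence
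$z$ extends to a homomorphism on the root lattice, and by divisibility to all
characters. Changing the splitting $\cA \cong A_T \times BT$, we make all $z_{\beta}$
trivial.

Thus $\cY$ and $\cM$ have the same torus-fixed locus $\cA$, and isomorphic sheaves
$\cN_{\beta}$. In both cases the fiber of $\cL_{\beta}$ at the origin is $\fg_{\beta}$, and
we scale the isomorphisms to be the identity on it. The two brackets $\mu_{\beta\gamma}$
lie in a space of dimension one, and both induce the Lie bracket
$\fg_{\beta} \otimes \fg_{\gamma} \to \fg_{\beta+\gamma}$. So they are equal.

\subsection*{Step 3.}
Let $\widehat{\cY}$ and $\widehat{\cM}$ be the formal neighborhoods of $\cA^{\circ}$ in
$\cY$ and $\cM$.

\begin{proposition} \label{prop:formal}
$\widehat{\cY}$ is isomorphic to $\widehat{\cM}$.
\end{proposition}
\begin{proof}
Put $N = \bigoplus_{\beta} \cN_{\beta}$ on $A^{\circ}$, and let $\widehat{N}$ be its
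completion along the zero section. Over affine open subsets of $A^{\circ}$, both formal
stacks are isomorphic to $[\widehat{N}/T]$, by smoothness and the reductivity of $T$. So
they define torsors under the sheaf $\mathfrak{G}$ of automorphisms of $[\widehat{N}/T]$
that are the identity on $\cA^{\circ}$ and on $N$. These are the $T$--equivariant
automorphisms of $\widehat{N}$ with this property, modulo the action of invariant
$T$--valued functions.

The order of vanishing filters $\mathfrak{G} = \mathfrak{G}_1 \supset \mathfrak{G}_2
\supset \cdots$. The quotient $\fD_j = \mathfrak{G}_j/\mathfrak{G}_{j+1}$ consists of the
invariant vector fields on $N$ of degree $j$, modulo those coming from $\ft$. With
\begin{equation*}
  \cS_j = (\Sym^j N^{\vee})^T \qquad\text{and}\qquad
  \cV_j = (\Sym^{j+1} N^{\vee} \otimes N)^T,
\end{equation*}
there is an exact sequence
\begin{equation} \label{eq:D}
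  0 \longrightarrow \cV_j/(\cS_j \otimes \ft) \longrightarrow \fD_j \longrightarrow
  \cS_j \otimes T_0A_T \longrightarrow 0.
\end{equation}
The inclusion $\cS_j \otimes \ft \subset \cV_j$ splits, because it comes from a map of
representations of the reductive structure group of $\bigoplus \cN_{\beta}$. By Lemma
\ref{lemma:cohomology}.ii, we may compute $H^1$ of these tensor bundles on $A_T$, and test
the vanishing of classes in $H^2$ defined on $A_T$ there. Corollary
\ref{cor:cohomology} gives $H^1(\fD_j) = 0$ for $j \geq 3$.

We have $\fD_1 = \cV_1$. The class of each torsor in $H^1(\cV_1)$ is represented by the
quadratic terms of its transition maps. The Hessians of the transition maps represent the
Atiyah class, so this class is $\mu$, up to a universal constant. By Step 2 the two torsors
are therefore isomorphic modulo $\mathfrak{G}_2$. Let $\omega \in H^1(\fD_2)$ be the
obstruction to lifting an isomorphism modulo $\mathfrak{G}_3$. It remains to prove
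$\omega = 0$. This class lifts to the twisted form of the abelian sheaf
$\mathfrak{G}_2/\mathfrak{G}_4$, whose connecting map is the bracket with $\mu$. So
\begin{equation} \label{eq:closed}
  [\mu, \omega] = 0 \quad\text{in } H^2(\fD_3).
\end{equation}

Put $U_{\alpha} = H^1(\cN_{\alpha}^{\vee} \otimes \cN_{-\alpha}^{\vee})$, so that
$H^1(\cS_2) = \bigoplus_{\alpha > 0} U_{\alpha}$. We claim that the connecting map of
\eqref{eq:D} is injective on $H^1(\cS_2) \otimes T_0A_T$. It sends $\eta \otimes \xi$ to the
product of $\eta$ with the Atiyah class of $N$ in the direction $\xi$. For
$\beta \neq \pm\alpha$, consider its component in
$\cN_{\alpha}^{\vee} \otimes \cN_{-\alpha}^{\vee} \otimes \mathcal{E}nd(\cN_{\beta})$, modulo
scalar endomorphisms. The Atiyah class $T_0A \to \Ext^1(\cN, \cN)/H^1(\cO)$ is injective,
since translation moves the singular point of $\cN$. Pullback along the surjection
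$(\alpha, \beta): A_T \to A^2$ is injective on cohomology. By the K\"unneth formula, this
component therefore has kernel $U_{\alpha} \otimes \ker(d\beta)$ on
$U_{\alpha} \otimes T_0A_T$. These kernels have intersection $0$, which proves the claim.

So $\omega$ lifts to $H^1(\cV_2)$. Write $v_{\beta}$ for the $\cN_{\beta}$--coordinate on $N$.
By Corollary \ref{cor:cohomology}.iii, the lift is a sum of terms $\omega^{\alpha}_{\beta}$,
for $\alpha > 0$ and $\beta \in \Phi$, with inputs $v_{\alpha}, v_{-\alpha}, v_{\beta}$ and
values in $\cN_{\beta}$. Comparing dimensions in the corollary gives
\begin{equation} \label{eq:scalar}
  \omega^{\alpha}_{\beta} = \eta^{\alpha}_{\beta}\, v_{\beta}
  \quad\text{for a unique } \eta^{\alpha}_{\beta} \in U_{\alpha},
\end{equation}
provided that $\beta \neq \pm\alpha$.

Since $H^1(\cS_3) = 0$, equation \eqref{eq:closed} says that $[\mu, \omega] \in H^2(\cV_3)$
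lies in $H^2(\cS_3) \otimes \ft$. So a component vanishes whenever its output root is not among
its input roots. Fix $\alpha$, and let $\beta + \gamma$ be a root different from $\pm\alpha$.
The component with inputs $\alpha, -\alpha, \beta, \gamma$ is of this kind. No three of these
inputs have sum $0$, so its vanishing reads
\begin{equation*}
  \mu(\omega^{\alpha}_{\beta}, v_{\gamma}) + \mu(v_{\beta}, \omega^{\alpha}_{\gamma})
  = \eta^{\alpha}_{\beta+\gamma}\, \mu(v_{\beta}, v_{\gamma}),
\end{equation*}
where all three cup products are taken in the same order. We may assume
$\gamma \neq \pm\alpha$. Then $\mu(\zeta, v_{\gamma}) = 0$ for
\begin{equation*}
  \zeta = \omega^{\alpha}_{\beta} -
  (\eta^{\alpha}_{\beta+\gamma} - \eta^{\alpha}_{\gamma})\, v_{\beta}.
\end{equation*}
This identity holds on $A_T$, so $\zeta$ vanishes on $(\ker \gamma)^0$ by Lemma
\ref{lemma:unit}. That subvariety surjects onto $A_T/(\ker \alpha)^0$, so it detects all
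classes pulled back from this quotient. If $\beta = \pm\alpha$, then $\zeta$ is such a class,
by the K\"unneth formula and the vanishing in degrees $\leq 0$ in Corollary
\ref{cor:cohomology}.iii. Otherwise $\zeta = \eta v_{\beta}$, where $\eta \in U_{\alpha}$ is
such a class and is recovered by taking the trace on $\cN_{\beta}$. In both cases $\zeta = 0$.

Thus \eqref{eq:scalar} holds for all $\beta$, and
$\eta^{\alpha}_{\beta+\gamma} = \eta^{\alpha}_{\beta} + \eta^{\alpha}_{\gamma}$ whenever
$\beta + \gamma$ is a root other than $\pm\alpha$. The roots with negative pairing against a
given $\beta$ span a space of dimension $\ell \geq 3$. So we can choose such a root $\gamma$
outside the span of $\alpha$ and $\beta$. The sums $\beta + \gamma$ and
$(\beta+\gamma) + (-\beta)$ then give $\eta^{\alpha}_{-\beta} = -\eta^{\alpha}_{\beta}$. Now
additivity also follows for $\beta + \gamma = \pm\alpha$, by moving $\gamma$ to the other side.
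Hence $\eta^{\alpha}_{\beta}$ is linear in $\beta$. This means that the lift of $\omega$ lies in
$H^1(\cS_2) \otimes \ft$, so $\omega = 0$.
\end{proof}

\subsection*{Step 4.}
Put $L = \det \bbT$. On $\cM$, this line bundle is the restriction of one on the stack
$\Bun_G$ of all $G$--bundles over $X$.

\begin{proposition} \label{prop:lefschetz}
The restriction $H^0(\cM, L^m) \to H^0(\widehat{\cM}, L^m)$ is bijective for all $m \geq 1$.
\end{proposition}
\begin{proof}
It is injective because $\cM$ is smooth and connected. Let $s$ be a formal section.

Choose a long root $\beta$ and a general $T$--bundle $E$ of degree $-\beta^{\vee}$. The
associated line bundle $E^{\beta}$ has degree $-2$. For $x \in X$, a principal part in
$E^{\beta}(x)|_x$ defines a modification of the $G$--bundle $E$ at $x$. These modifications form
an affine line. Its closure in the affine Grassmannian is a Hecke line, whose point at infinity
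is the $T$--bundle $E(\beta^{\vee}x)$. As $x$ varies, we get a family of $G$--bundles over the
ruled surface that compactifies the line bundle $E^{\beta} \otimes T_X$ of degree $-2g$. Away
from the section $\sigma$ at infinity, this family is pulled back from $H^1(X, E^{\beta})$ by a
map that contracts the zero section. So it descends to the normal projective cone $\Sigma$
obtained by this contraction. The curve $\sigma$ is an ample Cartier divisor on $\Sigma$, and it
maps to $\cA^{\circ}$ because $E$ is general.

Fix $x_0 \in X$. Consider the bundle of affine Grassmannians over $\Sigma$ that parameterizes
modifications of this family at $x_0$, and complete it along its unit section. The result is a
union of schemes finite and flat over $\Sigma$, with compatible maps to $\Bun_G$. On each of
them, $s$ defines a section of $L^m$ over the completion along $\sigma$. By the
Enriques--Severi--Zariski lemma, sections of a vector bundle on $\Sigma$ over this completion
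extend uniquely to $\Sigma$. So $s$ extends to a section $\tilde{s}$ on the whole formal
neighborhood of the unit section.

Let $\Gr$ be the affine Grassmannian of $E_0 = E(\beta^{\vee}x_0)$ at $x_0$, with base point $p$,
and let $t$ be a coordinate at $x_0$. The pullback of $L^m$ to $\Gr$ has some level $k > 0$. The
expansion $\hat{s}$ of $s$ at $p$ is a linear form on the vacuum module $V_k$ of the affine Lie
algebra $\hat{\fg}$. It is invariant under $H^0(X \setminus x_0, \ad E_0)$, since it is pulled
back from $\widehat{\cM}$.

The Hecke line $\mathfrak{l} \subset \Gr$ over $x_0$ is the closure of the orbit of $p$ under
the one-parameter group generated by $e = e_{-\beta}t^{-1}$. Over $\mathfrak{l}$, our bundle of
Grassmannians is $\mathfrak{l} \times \Gr$, with the graph of the inclusion as unit section. Near
$(p,p)$, the section $\tilde{s}$ is the pullback of $\hat{s}$. For $w \in U(\hat{\fg})$, apply $w$
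to $\tilde{s}$ in the second factor and restrict to the graph. This shows that the germ
$(w\hat{s})|_{\mathfrak{l}}$ extends to a global section of $\cO_{\mathfrak{l}}(k)$. Hence
$e^{k+1}w\hat{s}$ vanishes at $p$ for every $w$.

So $\hat{s}$ vanishes on the submodule of $V_k$ generated by $e^{k+1}$ applied to the vacuum
vector. The quotient by this submodule is the integrable module $V_k^{\mathrm{int}}$
\cite[Chapter 10]{Kac}. The linear forms on $V_k^{\mathrm{int}}$ that are invariant under
$H^0(X \setminus x_0, \ad E_0)$ are exactly the expansions of sections of $L^m$ on $\Bun_G$
\cite{BL, Fa, KNR, LS}. Thus a global section has the same expansion as $s$ at $E_0$. It equals
$s$ on $\widehat{\cM}$, because $A^{\circ}$ is connected.
\end{proof}

\subsection*{Step 5.}
Choose $m$ such that $L^m$ descends to very ample line bundles $L_Y$ on $Y$ and $L_M$ on
$M = M_G(X)$. The isomorphism of Proposition \ref{prop:formal} respects $\det \bbT$. Together with
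Proposition \ref{prop:lefschetz}, it gives an injection of graded rings
\begin{equation*}
  \bigoplus\nolimits_k H^0(Y, L_Y^k) \hookrightarrow \bigoplus\nolimits_k H^0(M, L_M^k).
\end{equation*}
Both varieties have dimension $d = (g-1)\dim G$. By Proposition \ref{prop:topology}.iii, the degree
$L_Y^d$ equals the corresponding degree on $M_G(X_0)$. By the Verlinde formula, the latter depends
only on the genus. Hence $L_Y^d = L_M^d$.

Suppose that the linear system $H^0(Y, L_Y)$ had a base point on $M$. For large $k$, all of
$H^0(Y, L_Y^k)$ would then vanish there to order $k$. As $L_M$ is very ample, this imposes at least
$ck^d$ conditions on $H^0(M, L_M^k)$ for some $c > 0$, contradicting $L_Y^d = L_M^d$.

So the injection defines a surjective morphism $M \to Y$ under which $L_Y$ pulls back to $L_M$. It is
finite because $L_M$ is ample, and it has degree one because $L_Y^d = L_M^d$. Since $Y$ is normal, it is
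an isomorphism. This proves Theorem \ref{thm:main}. \qed

\end{document}
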